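\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Ba}{{\mathbb B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\sd}{{\mathsf d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Spec}{\operatorname{Spec}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Crystalline order of matter in strong magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $K$ nuclei of charge $Z$ and $KZ$ electrons, with Coulomb interactions, in a constant magnetic field of strength $Z^{4/3}\lesssim B\ll Z^3$. For an interval of densities we prove that, in the ground states and the low temperature Gibbs states of the many-body Hamiltonian, all but a small fraction of the nuclei are surrounded by a large piece of a face-centred cubic lattice. The exceptional fraction tends to zero as $Z\to\infty$, uniformly in the thermodynamic limit. We also prove that this order is lost at high density.
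\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}~\\
The surface of a neutron star is thought to consist of heavy atoms, pressed together by gravity, in a very strong magnetic field \cite{Ru,La}. The mathematical theory of atoms and molecules in such fields is due to Lieb, Solovej and Yngvason \cite{LSY1,LSY2,Y}. They proved that for $B\ll Z^3$ the energy and the density are given to leading order by a magnetic Thomas-Fermi (MTF) theory. Fournais \cite{Fo} proved that in the same region MTF-theory also gives the current of an atom. In these works the nuclei are few and their positions are prescribed. Here we let the Hamiltonian determine the positions of a macroscopic number of nuclei, and we show that they arrange themselves on a lattice.

Let ${\bf B}=(0,0,B)$ and ${\bf A}(x)=\frac12{\bf B}\times x$, and let $H_{\bf A}=({\bf p}+{\bf A})^2+\sigma\cdot{\bf B}$ be the Pauli operator. For $K$ nuclei of charge $Z\in\mathbb N$ and $N=KZ$ electrons, the Hamiltonian is
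\begin{align}
H&=H_{\rm kin}+\sum_{i<j}\frac1{|x_i-x_j|}-\sum_{j,k}\frac Z{|x_j-y_k|}+\sum_{k<l}\frac{Z^2}{|y_k-y_l|},\label{eq:H}\\
H_{\rm kin}&=\sum_{j=1}^N H_{\bf A}^{(j)}+\frac1m\sum_{k=1}^K\Big(\big(-i\nabla_{y_k}-Z{\bf A}(y_k)\big)^2-ZB\Big).\nonumber
\end{align}
The electrons are fermions with spin $\frac12$. The nuclei are spinless bosons or fermions, $m$ is the mass ratio, and we have subtracted their zero-point energy in the field. All particles are confined, by Dirichlet conditions, to the cube $[0,\ell L]^3$. We write $E^{\rm Q}=\inf\Spec H$ and
\begin{equation}
\ell:=Z^{1/5}B^{-2/5},\qquad \cE:=Z^2/\ell=Z^{9/5}B^{2/5},\qquad\beta:=B/Z^{4/3}.
\end{equation}
Thus $\ell$ and $\cE$ are the size and the energy of one atom. The scaled configuration of the nuclei is $X=\{y_1/\ell,\dots,y_K/\ell\}\subset\Lambda_L:=[0,L]^3$.

The face-centred cubic (fcc) lattice with nearest neighbour distance $a$ is
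$$
\cL_a:=\tfrac a{\sqrt2}\{k\in\mathbb Z^3:\ k_1+k_2+k_3\text{ is even}\}.
$$
Its volume per point is $v(a):=a^3/\sqrt2$. We use $a$ to parametrise the density. We fix $a>0$ and $\beta_\infty\in(0,+\infty]$, and consider sequences of parameters such that
\begin{equation}\label{eq:seq}
\begin{gathered}
Z\to\infty,\qquad\beta\to\beta_\infty,\qquad B/Z^3\to0,\\
K\to\infty,\qquad L^3=v(a)K,\qquad1\le m\le e^Z.
\end{gathered}
\end{equation}
No relation between $K$ and the other parameters is assumed.

In the units $\ell$ and $\cE$, MTF-theory is defined by the functions
\begin{equation}\label{eq:F}
F_\beta(t):=\frac1{3\pi^2}\Big(t_+^{3/2}+2\sum_{j\ge1}(t-2j\beta^{3/5})_+^{3/2}\Big),\qquad
\tau_\beta(s):=\sup_{t\geq0}\big(st-F_\beta(t)\big).
\end{equation}
The sum is absent if $\beta=\infty$. We omit the index when it equals $\beta_\infty$. For a finite set $X\subset\R^3$ let $V_X(z)=\sum_{x\in X}|z-x|^{-1}$ and $U_X=\sum_{\{x,y\}\subset X}|x-y|^{-1}$. Let $D(\rho)=\frac12\iint\rho(z)\rho(z')|z-z'|^{-1}dzdz'$, and define
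\begin{gather*}
\cC_X[\rho]:=D(\rho)-\int V_X\rho+U_X,\qquad
\cE^{\rm MTF}_X[\rho]:=\int\tau(\rho)+\cC_X[\rho],\\
E^{\rm MTF}(X):=\inf\Big\{\cE^{\rm MTF}_X[\rho]:\ \rho\ge0,\ \int\rho=|X|\Big\},\qquad E_{\rm at}:=E^{\rm MTF}(\{0\}).
\end{gather*}
In contrast to the non-magnetic case, the neutral MTF-atom has a \emph{finite} radius $R_0=R_0(\beta_\infty)$, see \cite{LSY2}. This suggests the following picture.
\begin{itemize}
\item $a\ge2R_0$. There is room for $K$ disjoint atoms. To leading order they do not interact.
\item $a$ slightly below $2R_0$. The atoms behave as elastic balls and form a densest packing. There are infinitely many densest packings, and interactions between pairs of touching atoms do not distinguish between them. The choice is made by a much weaker effect: the deformation of an atom at one contact is felt at its other contacts.
\item $a\ll R_0$. The electrons form a nearly uniform background. The body-centred cubic (bcc) lattice then has lower energy than the fcc lattice.
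\end{itemize}

\subsection{Results on the quantum system}~\\
We say that $X$ is \emph{$(R,\eta)$-close to a set $\cL$ at $x\in X$} if there is a congruent copy $\cL'\ni x$ of $\cL$ with two properties: every point of $X\cap\Ba(x,R)$ is within $\eta$ of $\cL'$, and every point of $\cL'\cap\Ba(x,R)$ is within $\eta$ of exactly one point of $X$. Here $\Ba(x,R)$ denotes a ball, and we always take $0<\eta<a/4$. The number of defects is
\begin{equation}
\cN_{R,\eta}(X):=\#\{x\in X:\ X\text{ is not $(R,\eta)$-close to $\cL_a$ at }x\}.
\end{equation}
We regard $\cN_{R,\eta}$ as a multiplication operator. A sequence of states (density matrices) $\Gamma$ has \emph{low energy} if $\tr[H\Gamma]\le E^{\rm Q}+o(K\cE)$.

\begin{thm}[Crystalline order]\label{thm:main}~\\
Let $\beta_\infty\in(0,+\infty]$. There exists $\delta_0>0$ such that the following holds if $2R_0-\delta_0<a<2R_0$. Along every sequence \eqref{eq:seq}, every sequence of states of low energy satisfies
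\begin{equation}\label{eq:main}
\frac1K\tr[\cN_{R,\eta}\Gamma]\to0\qquad\text{for all $R$ and }\eta.
\end{equation}
This applies to all ground states. It also applies to the Gibbs states $e^{-H/\vartheta}/\tr e^{-H/\vartheta}$ at all temperatures $\vartheta=o(Z^{4/5}B^{2/5})$.
\end{thm}

Since $K$ may grow arbitrarily fast, the thermodynamic limit may be taken first. For example, let $\beta_\infty=\infty$. Given $a,R,\eta$ and $\varepsilon>0$, there is a $C$ such that for $Z\ge C$, $CZ^{4/3}\le B\le C^{-1}Z^3$ and \emph{all} $K\ge C$, the expected number of defects in a ground state is at most $\varepsilon K$.

The restriction on the density cannot be removed. The structure changes under compression.

\begin{thm}[Loss of fcc order]\label{thm:high}~\\
Let $\beta_\infty\in(0,+\infty]$. For every sufficiently small $a$ there exist $R,\eta,c>0$ such that, along \eqref{eq:seq}, all states of low energy satisfy $\liminf K^{-1}\tr[\cN_{R,\eta}\Gamma]\ge c$.
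\end{thm}

We also obtain the equation of state at low pressure. Let $e(a)$ be the MTF-energy per nucleus of the lattice $\cL_a$, defined in \eqref{eq:ea} below.

\begin{thm}\label{thm:energy}~\\
If $a>2R_0-\delta_0$, then $E^{\rm Q}/(K\cE)\to e(a)$ along \eqref{eq:seq}. Moreover
$$
C^{-1}(2R_0-a)_+^8\le e(a)-E_{\rm at}\le C(2R_0-a)_+^8 .
$$
\end{thm}

Thus, to leading order, the pressure sets in at the volume $4\sqrt2(R_0\ell)^3$ per atom. The corresponding density is $\pi/\sqrt{18}$ times the one given by the spherical cell approximation used in the physics literature \cite{FGP,La}.

\begin{remark}~\\
Theorem~\ref{thm:main} is asymptotic. It gives order over arbitrarily many lattice spacings when $Z$ and $Z^3/B$ are large. It does not give order of infinite range at fixed $Z$ and $B$, and it does not determine the orientation of the lattice.
\end{remark}

\subsection{Crystallisation in MTF-theory}~\\
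Theorem~\ref{thm:main} rests on a lower bound in the limiting theory, in which no further limit is taken.

\begin{thm}\label{thm:MTF}~\\
Let $a$ be as in Theorem~\ref{thm:main}. There exist $p,C>0$, and for all $R,\eta$ a constant $c>0$, such that for all $L\ge1$ and all finite $X\subset\Lambda_L$,
\begin{equation}\label{eq:MTF}
E^{\rm MTF}(X)\ge e(a)|X|-p\big(L^3-v(a)|X|\big)+c\,\cN_{R,\eta}(X)-CL^2 .
\end{equation}
On the other hand, $E^{\rm MTF}(X)\le e(a)|X|$ for all finite $X\subset\cL_a$.
\end{thm}

If $L^3=v(a)K$, some translate of $\cL_a$ has at least $K$ points in $\Lambda_L$. Minimising configurations of $K$ nuclei in $\Lambda_L$ therefore have only $O(K^{2/3})$ defects. It also follows that $\cL_a$ is, up to congruence, the only periodic configuration of its density with minimal energy per nucleus.

Deriving crystals from the Schr\"odinger equation is a well-known problem, see \cite[Problem 13]{Si} and the review \cite{BL}. For Thomas-Fermi type models, periodicity was proved in one dimension by Blanc and Le Bris \cite{BLB}. For classical particles there are the theorems of Theil \cite{Th} in the plane and of Flatley and Theil \cite{FT} in space; the latter uses a three-body potential chosen for the purpose. For classical Coulomb gases see \cite{PS} in dimensions $8$ and $24$, \cite{MS} in the plane, and \cite{MN} for the minimisation among lattices in space. We know of no earlier result on the crystal structure of the three-dimensional system of electrons and nuclei.

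The division of a configuration into defects and an elastic part follows \cite{Th,FT}. To count the defects we use the local form of the Kepler conjecture, proved by Hales and Ferguson \cite{Ha1,HF}. Since the MTF-energy is not a sum of few-body terms, we do not try to expand it. We bound it from below by a trial electrostatic potential, assembled from pieces of the exact potential of the fcc crystal. The same trial potential gives a lower bound on $H$ which is uniform in $K$.

\subsection{Organisation of the paper}~\\
Section~\ref{sec:ineq} collects semiclassical and electrostatic inequalities. Section~\ref{sec:pack} contains the geometric estimate. In Section~\ref{sec:per} we study the potential of the fcc crystal, and in Section~\ref{sec:trial} we construct the trial potential. These three sections contain the main ideas. Theorem~\ref{thm:MTF} is proved in Section~\ref{sec:MTF}, Theorems~\ref{thm:main} and~\ref{thm:energy} in Section~\ref{sec:Q}, and Theorem~\ref{thm:high} in Section~\ref{sec:high}. All constants may depend on $\beta_\infty$.

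\section{Useful inequalities}\label{sec:ineq}

\subsection{Semiclassical bounds}~\\
For a state of $N=KZ$ electrons with density $\varrho$, define the scaled density $\rho(z)=Z^{-1}\ell^3\varrho(\ell z)$, so that $\int\rho=K$. The scaled kinetic energy and repulsion are
$$
{\mathsf t}=\cE^{-1}\Big\langle\sum_jH_{\bf A}^{(j)}\Big\rangle,\qquad
{\mathsf w}=\cE^{-1}\Big\langle\sum_{i<j}|x_i-x_j|^{-1}\Big\rangle .
$$
Fix a real, radial $g\in C_0^\infty(\Ba(0,1))$ with $\int g^2=1$. Put $g_r=r^{-3}g(\cdot/r)^2$ and $h=(Z\ell)^{-1/2}=(B/Z^3)^{1/5}$.

\begin{prop}\label{prop:sc}~\\
Suppose that $\beta$ is bounded away from zero. For all states, all functions $U\ge0$ and all $r>0$,
\begin{align}
{\mathsf t}&\ge\int\rho\,U-C\int(U^{3/2}+U^{5/2}),\label{eq:LT}\\
{\mathsf t}&\ge\int\rho\,(U*g_r)-\int F_\beta(U)-Ch^2r^{-2}K,\label{eq:coh}\\
{\mathsf w}&\ge D(\rho)-CZ^{-2/3}({\mathsf t}+K).\label{eq:LO}
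\end{align}
Conversely, for every $\rho\ge0$ with $\int\rho=K$ there is a mixed state with scaled density $\rho*g_r$ such that
\begin{equation}\label{eq:cohup}
{\mathsf t}\le\int\tau_\beta(\rho)+Ch^2r^{-2}K,\qquad{\mathsf w}\le D(\rho*g_r).
\end{equation}
\end{prop}

\begin{proof}
These are known results in scaled form. Inequality \eqref{eq:LT} is the magnetic Lieb-Thirring inequality \cite[Theorem 2.1]{LSY2}. The bounds \eqref{eq:coh} and \eqref{eq:cohup} are the coherent state bounds of \cite[Section 3]{LSY2}, the second combined with Lieb's variational principle \cite{Li}. The Lieb-Oxford inequality \cite{LO} reads ${\mathsf w}\ge D(\rho)-CZ^{-2/3}\int\rho^{4/3}$. Taking $U=\rho^{1/3}1_{\{\rho\ge1\}}$ in \eqref{eq:LT} gives $\int\rho^{4/3}\le{\mathsf t}+CK$, and \eqref{eq:LO} follows.
\end{proof}

\subsection{Trial potentials}~\\
From here to the end of Section~\ref{sec:MTF} we take $R_0$ as the unit of length. This replaces $F$ by $R_0^4F(\cdot/R_0)$. We only use the following properties of $f:=F'$. It vanishes on $(-\infty,0]$, is strictly increasing on $[0,\infty)$, is locally H\"older continuous, and satisfies, for some $c_0,t_0>0$,
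\begin{equation}\label{eq:f}
f(t)=c_0\sqrt t\quad(0\le t\le t_0),\qquad c_0\sqrt t\le f(t)\le C(t^{1/2}+t^{3/2})\quad(t\ge0).
\end{equation}

A function $\phi\ge0$ is \emph{admissible} for $X$ if it has compact support and $\phi-V_X\in H^1_{\rm loc}\cap L^\infty$. For such $\phi$ let
\begin{gather*}
S_X[\phi]:=U_X-\frac1{8\pi}\int|\nabla(V_X-\phi)|^2-\int F(\phi),\\
\|\phi\|_*:=\int\big(|\nabla\phi|+\phi+\phi^{11/4}\big),\qquad\fe(\phi):=\frac1{8\pi}|\nabla\phi|^2+F(\phi).
\end{gather*}
Recall that
\begin{equation}\label{eq:Dsup}
D(\mu)=\sup_u\Big\{\int u\,d\mu-\frac1{8\pi}\int|\nabla u|^2\Big\},
\end{equation}
where $u$ vanishes at infinity. The choice $u=V_X-\phi$ gives the dual principle, which goes back to Firsov \cite{Fi}:
\begin{equation}\label{eq:dual}
\cC_X[\rho]\ge S_X[\phi]+\int F(\phi)-\int\rho\,\phi,\qquad\text{hence}\qquad E^{\rm MTF}(X)\ge S_X[\phi].
\end{equation}

Let $r_0$ be so small that the balls $\Ba(x,r_0)$, $x\in X$, are disjoint. Let $\fm_x$ be the uniform probability measure on $\partial\Ba(x,r_0)$, and let $k_x(z)=(|z-x|^{-1}-r_0^{-1})_+$. Denote their sums over $x\in X$ by $\fm_X$ and $k_X$. By Newton's theorem, $V_X-k_X$ is the potential of $\fm_X$, and $D(\fm_X)=U_X+|X|/(2r_0)$. Therefore
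\begin{align}
\cC_X[\rho]&=D(\rho-\fm_X)-\int\rho\,k_X-\frac{|X|}{2r_0},\label{eq:Cloc}\\
S_X[\phi]&=\int\phi\,d\fm_X-\frac{|X|}{2r_0}-\int\Big(\frac1{8\pi}|\nabla(\phi-k_X)|^2+F(\phi)\Big).\label{eq:Sloc}
\end{align}
The second formula shows that $S_X$ is a local functional.

Let $\phi_0$ be the potential of the neutral atom \cite[Section 4]{LSY2}, and put $\phi_x=\phi_0(\cdot-x)$. The function $\phi_0$ is radial, decreasing and admissible for $\{0\}$, and its support is the unit ball. It satisfies $S_{\{0\}}[\phi_0]=E_{\rm at}$ and $\Delta\phi_0=4\pi f(\phi_0)$ away from the origin. On $[\frac12,1]$ the function $u(r)=r\phi_0(r)$ satisfies $u''\asymp\sqrt u$ and $u(1)=u'(1)=0$. Hence $u'^2\asymp u^{3/2}$, and with $d=(1-r)_+$ we get
\begin{equation}\label{eq:edge}
cd^4\le\phi_0\le Cd^4,\qquad|\phi_0'|\le Cd^3,\qquad|\phi_0''|\le Cd^2\qquad(r\ge\tfrac12).
\end{equation}

The next lemma is a quantitative form of Teller's theorem (cf.\ \cite{LS}).

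\begin{lemma}\label{lem:teller}~\\
Let $\phi$ be admissible for $X$, let $x\notin X$, and put $\phi'=\max(\phi,\phi_x)$. Then $\phi'$ is admissible for $X'=X\cup\{x\}$, $\|\phi'\|_*\le\|\phi\|_*+C$, and $S_{X'}[\phi']\ge S_X[\phi]+E_{\rm at}$. If $\phi\ge\frac12\phi_y$ for all $y\in X$, then
\begin{equation}\label{eq:teller}
S_{X'}[\phi']\ge S_X[\phi]+E_{\rm at}+c\,\big(2-\dist(x,X)\big)_+^8 .
\end{equation}
\end{lemma}

\begin{proof}
For small $r_0$ we have $\phi'=\phi_x$ on $\Ba(x,r_0)$, and $\phi'=\phi$ on the other balls. So $\phi'$ is admissible, and \eqref{eq:Sloc} gives
$$
S_{X'}[\phi']=S_X[\phi]+E_{\rm at}+\int\fe\big(\min(\phi,\phi_x)\big).
$$
Let $y\in X$ and $t=2-|x-y|>0$. The lens $\Ba(x,1-\frac t4)\cap\Ba(y,1-\frac t4)$ has volume at least $ct^2$. On this lens $F(\frac12\min(\phi_x,\phi_y))\ge ct^6$ by \eqref{eq:edge}. This proves \eqref{eq:teller}. Finally, $\|\phi'\|_*\le\|\phi\|_*+\|\phi_0\|_*$.
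\end{proof}

\section{An estimate on packings}\label{sec:pack}

A \emph{close packing} is a stack of triangular layers, each resting in the hollows of the previous one. It divides space into regular tetrahedra and octahedra. Each edge belongs to two of each, and each point is a vertex of eight tetrahedra and six octahedra. The twelve neighbours of a point form a cuboctahedron (\emph{type c}) or an anticuboctahedron (\emph{type h}). Conversely, a packing in which every point has one of these two neighbourhoods is a close packing \cite[Section 1.3]{Ha2}. It is an fcc lattice if only type c occurs.

Let $1.9\le a_0\le2$. Let $V\subset\R^3$ be a maximal set with mutual distances at least $a_0$. We fix a small absolute constant $\eta_0$ and call $x\in V$ \emph{ordered} if $V$ is $(50,\eta_0)$-close at $x$ to a close packing with spacing $a_0$. An ordered point has a type. Near it, space is divided into almost regular tetrahedra and octahedra with vertices in $V$. We call them \emph{cells}, and we call their edges \emph{bonds}. The bonds are the pairs at distance less than $2.5$, and they determine the cells.

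A cell $T$ is determined up to congruence by its edge lengths, and it depends smoothly on them, because the regular tetrahedron and octahedron are infinitesimally rigid. We write $n_T$ for its number of vertices, $T_a$ for the regular cell of the same kind with edge length $a$, and
$$
u_T:=\sum_{b\subset T}(|b|-a_0),
$$
where the sum is over the edges of $T$. All terms of this sum are non-negative.

\begin{thm}[Hales and Ferguson]\label{thm:hales}~\\
There is a function $\Upsilon:V\to\R$ with the following properties. The constants do not depend on $V$ or $a_0$.
\begin{enumerate}[\normalfont(a)]
\item $\sum_{x\in V\cap\Lambda_L}\Upsilon(x)\le L^3+CL^2$ for $L\ge1$.
\item $\Upsilon(x)\ge v(a_0)$. For each $\eta>0$ there is a $c>0$ such that, if $\Upsilon(x)\le v(a_0)+c$, then exactly twelve other points of $V$ lie within $1.25a_0$ of $x$, and they are within $\eta$ of a neighbourhood of type c or h.
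\item If $x$ is ordered, then $\Upsilon(x)=\sum_{T\ni x}\Upsilon(x,T)$, where
$$
\big|\Upsilon(x,T)-|T_{a_0}|/n_T\big|\le Cu_T.
$$
If all vertices of $T$ are ordered, then $\sum_{x}\Upsilon(x,T)=|T|$.
\end{enumerate}
\end{thm}

\begin{proof}
We explain how this is contained in \cite{Ha1,HF}; see also \cite{Rev}. By scaling we may take $a_0=2$. These papers attach to each $x\in V$ a decomposition star and a score ${\rm sc}(x)$. Let $\delta_{\rm oct}$ be the packing density of the regular octahedron, and put
$$
\Upsilon(x)=\big(\tfrac{16\pi}3-{\rm sc}(x)\big)/(4\delta_{\rm oct}).
$$
By the construction of the score, $\Upsilon$ arises from the volumes of the Voronoi cells by moving bounded amounts over bounded distances. This gives (a). Part (b) is the main result of \cite[Section 1]{Ha1}: the score is a continuous function on a compact space of decomposition stars, its maximum corresponds to $\Upsilon=\sqrt{32}$, and at every maximum the points within distance $2.51$ form a neighbourhood of type c or h.

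Part (c) is read off from the scoring rules \cite[(3.8)--(3.12) in the arXiv version]{HF}. At an ordered point the score is a sum of terms ${\rm sc}(x,T)$, one for each of the fourteen cells. Let ${\rm sol}(x,T)$ be the solid angle of $T$ at $x$, and put $\Upsilon(x,T)=(\frac43{\rm sol}(x,T)-{\rm sc}(x,T))/(4\delta_{\rm oct})$. There are two cases.

In the first case $T$ is a tetrahedron, or an octahedron divided along a diagonal into four simplices of the $Q$-system. The score of each simplex $Q$ at a vertex is an average of values of the analytic function ${\rm vor}$ at the vertices of $Q$. Its four scores add up to $-4\delta_{\rm oct}|Q|+\frac43\sum_x{\rm sol}(x,Q)$. For regular $T$ with edge $2$, the function ${\rm vor}$ takes the same value at all four vertices, and this value is zero if $T$ is an octahedron. In the second case $T$ is an undivided octahedron. Then $\Upsilon(x,T)$ is the volume of the part of $T$ for which $x$ is the nearest vertex. In both cases (c) follows.
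\end{proof}

We need a version of this theorem that is exact at a spacing $a$ larger than the minimal distance $a_0$. The \emph{strain} of a bond is $s_b:=|b|-a$.

\begin{prop}\label{prop:pack}~\\
There are absolute constants $\epsilon,c,C,C_0>0$ such that the following holds for $a_0:=2-\epsilon\le a\le2$ and $L\ge1$. Let $X\subset\Lambda_L$ have mutual distances at least $a_0$, and extend it to a maximal set $V$. Then there is a set $Y\subset X$ of ordered points, whose cells have all their vertices in $X$, such that
\begin{equation}\label{eq:pack}
L^3+CL^2\ge v(a)|X|+\nu\sum_{b\in\cB}(s_b-C_0s_b^2)+c\,|X\setminus Y|.
\end{equation}
Here $\nu=v'(a)/6$, and $\cB$ is the set of edges of the cells with a vertex in $Y$. Moreover $C_0|s_b|\le\frac12$ for $b\in\cB$.
\end{prop}

\begin{proof}
{\bf Step 1. The volume of a cell.} At $T_a$, the derivatives of $|T|$ with respect to the edge lengths have a common value $\nu_T$ by symmetry. By scaling, $\nu_T>0$ and $2\nu_{\rm tet}+2\nu_{\rm oct}=\nu$. For small $\eta_0$ and $\epsilon$ we therefore have
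\begin{equation}\label{eq:vol}
|T|-|T_{a_0}|\ge cu_T,\qquad|T|-|T_a|\ge\nu_T\sum_{b\subset T}(s_b-C_0s_b^2),\qquad C_0|s_b|\le\tfrac12 .
\end{equation}

{\bf Step 2. The cost of defects.} Call $x\in V$ \emph{regular} if it is ordered and $V\cap\Ba(x,50)\subset X$. Let $I$ be the set of the other points of $V$. Put
$$
V_L=V\cap\Lambda_L,\qquad n=|I\cap\Lambda_L|+L^2,\qquad d(x)=\Upsilon(x)-v(a_0)\ge0 .
$$
There are absolute constants $R_1\ge50$ and $c_1>0$ such that $x$ is ordered whenever $d\le c_1$ on $V\cap\Ba(x,R_1)$. Indeed, by (b), a local limit of counterexamples with $R_1\to\infty$ and $c_1\to0$ would have only neighbourhoods of type c or h, and so would be a close packing. Hence every point of $I$ is within $R_1$ of a point of $V\setminus X$ or of a point with $d>c_1$. It follows that
\begin{equation}\label{eq:defect}
\sum_{x\in V_L,\ \dist(x,I)\le R_1}d(x)+v(a_0)|V_L\setminus X|\ge c_2n-CL^2 .
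\end{equation}

{\bf Step 3. Localisation.} For small $\kappa>0$ let
$$
\theta(x)=\min\{1,\kappa e^{\kappa\dist(x,I)}\}.
$$
Then $\theta\le\frac12$ within distance $R_1$ of $I$. By (a) and \eqref{eq:defect},
$$
L^3+CL^2-v(a_0)|X|\ge\frac{c_2}2n+\sum_{x\text{ regular}}\theta(x)d(x).
$$
By (c), $d(x)=\sum_{T\ni x}(\Upsilon(x,T)-|T_{a_0}|/n_T)$ for regular $x$. We insert this and sum cell by cell.

At most $Cn$ of the cells have a vertex in $I$. Each of these contributes at least $-C\kappa$. On the vertices of any other cell, $\theta$ varies by a factor of at most $e^{3\kappa}$. By (c) and \eqref{eq:vol}, such a cell contributes at least
$$
(\min\nolimits_T\theta)\,\big(|T|-|T_{a_0}|-C\kappa u_T\big)\ge0 .
$$
Let $\mathcal T$ be the set of cells with $\theta=1$ at all vertices. These contribute exactly $|T|-|T_{a_0}|$. We fix $\kappa$ small, independently of $\epsilon$, and obtain
\begin{equation}\label{eq:pack2}
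L^3+CL^2-v(a_0)|X|\ge\frac{c_2}4n+\sum_{T\in\mathcal T}(|T|-|T_{a_0}|).
\end{equation}

{\bf Step 4. Change of spacing.} Let $Y=\{x\in X:\dist(x,I)\ge\kappa^{-1}\log\kappa^{-1}+10\}$. Then $|X\setminus Y|\le Cn$, and all four cells at a bond of $\cB$ belong to $\mathcal T$. Counting vertices gives
$$
\sum_{T\in\mathcal T}(|T_a|-|T_{a_0}|)\ge(v(a)-v(a_0))|Y|\ge(v(a)-v(a_0))|X|-C\epsilon n .
$$
We estimate $|T|-|T_a|$ by \eqref{eq:vol}. There are at most $Cn$ terms with $b\notin\cB$, and each is at least $-C\epsilon$ because $s_b\ge-\epsilon$. For small $\epsilon$, \eqref{eq:pack2} now gives \eqref{eq:pack}.
\end{proof}

\section{The potential of the fcc crystal}\label{sec:per}

\subsection{The cell problem}~\\
Let $a\ge1.9$ and $r_0=\frac12$. For a domain $\Omega\supset\Ba(0,r_0)$ and a function $\psi$ with $\psi-k_0\in H^1(\Omega)$, put
\begin{equation}\label{eq:J}
J_\Omega[\psi]:=\int_\Omega\Big(\frac1{8\pi}|\nabla(\psi-k_0)|^2+F(\psi)\Big)-\int\psi\,d\fm_0+\frac1{2r_0}.
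\end{equation}
Write $\psi=\phi_0+w$ and $q(w)=F(\phi_0+w)-F(\phi_0)-f(\phi_0)w\ge0$. An integration by parts, using the equation for $\phi_0$, gives
\begin{equation}\label{eq:Jw}
J_\Omega[\psi]+E_{\rm at}=\int_\Omega\Big(\frac{|\nabla w|^2}{8\pi}+q(w)\Big)+\frac1{4\pi}\int_{\partial\Omega}w\,\partial_n\phi_0-\int_{\R^3\setminus\Omega}\fe(\phi_0).
\end{equation}

Let $W$ be the Voronoi cell of $\cL_a$ at the origin. It is given by $z\cdot n\le a/2$, where $n$ runs through the twelve unit vectors pointing to the neighbours. The functional $J_W$ is convex. It is coercive by the inequalities of Poincar\'e and Jensen. A minimiser $\phi^*$ solves
\begin{equation}\label{eq:EL}
-\Delta(\phi^*-k_0)+4\pi f(\phi^*)=4\pi\fm_0\quad\text{in }W,\qquad\partial_n\phi^*=0\quad\text{on }\partial W.
\end{equation}
Subsolutions of \eqref{eq:EL} lie below supersolutions, as one sees by testing with the positive part of the difference. So $\phi^*$ is unique and has cubic symmetry. Since $\partial_n\phi_0\le0$, we have $\phi^*\ge\phi_0$, with equality if $a\ge2$. The faces of $W$ lie in mirror planes of $\cL_a$. Hence $\phi^*$ extends to a periodic solution of $\Delta\phi^*=4\pi f(\phi^*)$ on $\R^3\setminus\cL_a$. By elliptic regularity it is $C^2$ there, and $\phi^*-k_0$ is bounded on $W$. We define
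\begin{equation}\label{eq:ea}
e(a):=-J_W[\phi^*],\qquad\rho^*:=f(\phi^*).
\end{equation}

\begin{lemma}\label{lem:up}~\\
For finite $Y\subset\cL_a$, the density $\rho_Y=\rho^*1_{Y+W}$ satisfies $\int\rho_Y=|Y|$ and $\cE_Y^{\rm MTF}[\rho_Y]\le e(a)|Y|$.
\end{lemma}

\begin{proof}
Testing \eqref{eq:EL} with $1$ gives $\int_W\rho^*=1$. Let $D_W$ be defined as in \eqref{eq:Dsup}, with $u\in H^1(W)$ and integrals over $W$. Taking the supremum in each cell separately gives
\begin{equation}\label{eq:neu}
D\Big(\sum_{y\in Y}\mu_y(\cdot-y)\Big)\le\sum_{y\in Y}D_W(\mu_y)
\end{equation}
for neutral charge distributions $\mu_y$ in $W$. Put $u=\phi^*-k_0$. By \eqref{eq:EL}, $D_W(\rho^*-\fm_0)=\frac1{8\pi}\int_W|\nabla u|^2$. Also $\tau(\rho^*)=\rho^*\phi^*-F(\phi^*)$. By \eqref{eq:Cloc}, the energy per cell is at most
$$
\int_W\Big(\rho^*u-F(\phi^*)+\frac{|\nabla u|^2}{8\pi}\Big)-\frac1{2r_0}.
$$
Testing \eqref{eq:EL} with $u$ shows that this equals $-J_W[\phi^*]$.
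\end{proof}

From now on $a=2-\delta$. We introduce a constant $M\ge1$, to be fixed in Section~\ref{sec:MTF}, and we assume that $\delta>0$ is small depending on $M$. Constants depend on $M$ or $\delta$ only when a subscript says so.

\begin{lemma}\label{lem:per}~\\
Let $w^*=\phi^*-\phi_0$. Then the following holds in $W$.
\begin{enumerate}[\normalfont(i)]
\item $0\le w^*\le C\delta^4$, and $\phi^*(z)=0$ for $|z|\ge1+C\delta$.
\item $\phi^*\le C_M\delta^4$ and $|\nabla\phi^*|\le C_M\delta^3$ for $|z|\ge1-3M\delta$.
\item $\int_W(|\nabla w^*|^2+q(w^*))\le C\delta^8$, and $c\delta^8\le e(a)-E_{\rm at}\le C\delta^8$.
\item The integral $\lambda$ of $\fe(\phi^*)$ over one face of $W$ satisfies $c\delta^7\le\lambda\le C\delta^7$.
\end{enumerate}
\end{lemma}

\begin{proof}
At any point at most two of the functions $\phi_y$, $y\in\cL_a$, are non-zero. Where two are non-zero, both are $O(\delta^4)$. By \eqref{eq:f}, the function $\bar\phi=\sum_y\phi_y+C\delta^4$ satisfies $f(\bar\phi)\ge\sum_yf(\phi_y)$ for large $C$. So $\bar\phi$ is a supersolution, and $w^*\le C\delta^4$ in $W$. If $z\in W$ and $|z|\ge1+C_1\delta$, then $\phi^*\le C\delta^4$ on $\Ba(z,C_1\delta)$. For small $c$ the function $c|\cdot-z|^4$ is a supersolution in this ball, and for large $C_1$ it exceeds $\phi^*$ on the boundary. Hence $\phi^*(z)=0$. This proves (i).

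Part (ii) follows from (i), \eqref{eq:edge} and the interior gradient estimate on balls of radius $\delta$, on which $|\Delta\phi^*|\le C_M\delta^2$.

The support of $\phi^*$ meets $\partial W$ in a set of area $O(\delta)$. For $\psi=\phi^*$ the boundary term in \eqref{eq:Jw} is therefore $O(\delta^8)$. The last integral in \eqref{eq:Jw} is of exact order $\delta^8$. Since $J_W[\phi^*]\le J_W[\phi_0]$, we get (iii).

The upper bound in (iv) follows from (i) and from (ii) with $M=1$. For the lower bound, write $z=tn+y$ with $y\perp n$. By \eqref{eq:edge},
\begin{equation}\label{eq:low}
\phi^*\ge\phi_0\ge c\delta^4\qquad\text{if }0<t\le a/2\text{ and }|y|\le\sqrt\delta/2 .
\end{equation}
Thus $F(\phi^*)\ge c\delta^6$ on a disc of area $\pi\delta/4$ in the face.
\end{proof}

\subsection{Changing the length of a bond}~\\
Let $\Ba=\Ba(0,1.01)$. We regard $\phi^*$ as a function on $W\cap\Ba$. This domain is the ball with twelve caps removed, and each cap lies within $10^\circ$ of one of the directions $n$. Fix $n$, use the coordinates $z=tn+y$, and put $t_1=a/2-(M+1)\delta$.

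Let $\zeta(y)=\zeta_0(y/\sqrt\delta)$, where $\zeta_0$ is smooth, radial and supported in $|y|<\frac12$, with $0\le\zeta_0\le1=\zeta_0(0)$. Put $\omega(t,y)=\zeta(y)\min\{1,(t-t_1)_+/\delta\}$. For $|s|\le M\delta$, \emph{stretching by $s$} in the direction $n$ means the following. We move the face to $t=(a+s)/2$, and for $t>t_1$ we replace $\phi^*$ by
\begin{equation}\label{eq:stretch}
\psi_s=\psi^0_s-\kappa_M\delta^3s\,\omega,\qquad\psi_s^0(t,y)=\phi^*(\min(t,a/2),y).
\end{equation}
\emph{Capping} the direction $n$ means that we restore the cap $\Ba\cap\{t>a/2\}$, and extend $\phi^*$ to it by
\begin{equation}\label{eq:cap}
\phi_0(t,y)+w^*(a/2,y)\big(1-(t-a/2)/\delta\big)_+ .
\end{equation}
In both cases the new function vanishes near $\partial\Ba$.

\begin{lemma}\label{lem:bond}~\\
For a suitable $\kappa_M>0$, stretching by $s$ increases $J$ by at most
$$
\tfrac12\lambda s-c_M\delta^6s^2 .
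$$
Capping increases $J$ by at most $C\delta^8$. The new functions are at least $\frac12\phi_0$.
\end{lemma}

\begin{proof}
The claims on capping follow from Lemma~\ref{lem:per}: the new part of the support has volume $O(\delta^2)$, and $\fe=O(\delta^6)$ there.

We first consider $\psi_s^0$. If $s\ge0$, it increases $J$ by exactly $\lambda s/2$, because $\partial_t\phi^*=0$ on the face. For $s<0$ we use the conservation of momentum flux. With integrals over the cross sections of $\Ba$, the equation for $\phi^*$ gives
$$
\frac d{dt}\int\Big(\fe(\phi^*)-\frac1{4\pi}(\partial_t\phi^*)^2\Big)dy=0\qquad(t_1\le t\le a/2).
$$
Hence $\int\fe(\phi^*)\,dy\ge\lambda$ on each section. Removing a slab of width $|s|/2$ therefore lowers $J$ by at least $\lambda|s|/2$. For both signs of $s$, the increase is at most $\lambda s/2$.

The first variation of $J$ at $\psi_s^0$ in the direction $\omega$ is
$$
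A=\int\Big(\frac1{4\pi}\nabla\psi^0_s\cdot\nabla\omega+f(\psi_s^0)\,\omega\Big).
$$
Let $\Phi(t)=\int\zeta\phi^*\,dy$. Then $\Phi'(a/2)=0$. By \eqref{eq:low} and Lemma~\ref{lem:per}(ii),
$$
\Phi''(t)=\int\big(4\pi f(\phi^*)\zeta-\phi^*\Delta_y\zeta\big)dy\ge c\delta^3-C_M\delta^4\ge c'\delta^3\qquad(t_1\le t\le a/2).
$$
Integration by parts gives
$$
A=\frac1{4\pi}\Phi'\Big(\frac{a+s}2\Big)\quad(s<0),\qquad A=\frac s{8\pi}\Phi''\Big(\frac a2\Big)\quad(s>0).
$$
In both cases $sA\ge c\delta^3s^2$.

On the support of $\omega$ we have $c\delta^4\le\psi^0_s\le C_M\delta^4$. For small $\kappa_M$ it follows that $\psi_s\ge\frac12\psi_s^0\ge\frac12\phi_0$, and that $f'\le C\delta^{-2}$ between $\psi_s^0$ and $\psi_s$. Moreover $|\nabla\omega|\le C\delta^{-1}$, and the support of $\omega$ in the domain has volume at most $C_M\delta^2$. Passing from $\psi_s^0$ to $\psi_s$ therefore increases $J$ by at most
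$$
-\kappa_M\delta^3sA+C_M(\kappa_M\delta^3s)^2\le-(c\kappa_M-C_M\kappa_M^2)\,\delta^6s^2 .
$$
We choose $\kappa_M$ small.
\end{proof}

\subsection{Stacking faults}~\\
Let $\Pi$ be the plane $z_1+z_2+z_3=0$. It contains six of the twelve directions. Keeping one half of the cuboctahedron and reflecting it in $\Pi$ produces the anticuboctahedron. We apply the same operation to $W$ and $\phi^*$, and call the results $W^{\rm h}$ and $\phi^{\rm h}$. Since $\phi^*$ is even, $J_{W^{\rm h}}[\phi^{\rm h}]=J_W[\phi^*]$. The next lemma shows that $\phi^{\rm h}$ has a kink and can be improved. This is what selects the fcc lattice.

Fix $\eta_1\in(0,\frac1{10})$ with $2\phi_0(1-\eta_1)<t_0$. Let $\Sigma=\{1-\eta_1<|z|<1-\eta_1/2\}$.

\begin{lemma}\label{lem:kink}~\\
There is a $\xi\in C_0^\infty(\Sigma)$, depending on $\delta$, such that for all small $\gamma>0$,
$$
J_{W^{\rm h}}[\phi^{\rm h}+\gamma\xi]\le-e(a)-\gamma+C_\delta\gamma^2 .
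$$
\end{lemma}

\begin{proof}
On $\Sigma$ we have $c<\phi^*<t_0$. The first variation of $J$ at $\phi^{\rm h}$ is a non-zero multiple of $\int_\Pi\xi\,\partial_\perp\phi^*$, where $\partial_\perp$ is the normal derivative. It suffices to show that $\partial_\perp\phi^*$ does not vanish identically on $\Pi\cap\Sigma$.

Suppose that it does. The function $\phi^*$ is real analytic where $0<\phi^*<t_0$, because the equation is analytic there. It has the same Cauchy data on $\Pi\cap\Sigma$ as its mirror image, so the two agree on $\Sigma$. Let $n=(1,1,0)/\sqrt2$. Its mirror image is $n'=-(1,1,4)/(3\sqrt2)$. We have $\phi^*(tn)=\phi^*(tn')$ for $1-\eta_1<t<1-\eta_1/2$.

By Lemma~\ref{lem:per}(i) and the symmetry $t\mapsto a-t$, we have $0<\phi^*(tn)<t_0$ for $1-\eta_1<t\le t_2:=1+\eta_1/2$. By analytic continuation in $t$, the identity $\phi^*(tn)=\phi^*(tn')$ holds up to $t=t_2$. But the scalar product of $n'$ with each of the twelve directions is at most $5/6$. So $t_2n'\in W$, and $\phi^*(t_2n')=0$ by Lemma~\ref{lem:per}(i). This is a contradiction.
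\end{proof}

\section{Construction of the trial potential}\label{sec:trial}

Let $X$ and $Y$ be as in Proposition~\ref{prop:pack}. Let $G$ be the set of $x\in Y$ such that $|s_b|\le M\delta$ for all edges of all cells at $x$. Let $G^{\rm h}$ be the set of points of $G$ of type h, and let $\cB_G\subset\cB$ be the set of bonds with both ends in $G$.

\begin{prop}\label{prop:trial}~\\
There is a $\gamma=\gamma(\delta,M)>0$ and an admissible potential $\phi$ for $G$ such that $\|\phi\|_*\le C|G|$, $\phi\ge\frac12\phi_x$ for all $x\in G$, and
\begin{equation}\label{eq:trial}
S_G[\phi]\ge e(a)|G|+\sum_{b\in\cB_G}\big(-\lambda s_b+c_M\delta^6s_b^2\big)+\frac\gamma2|G^{\rm h}|-C\delta^8|X\setminus G| .
\end{equation}
\end{prop}

It is important that the last constant does not depend on $M$.

\begin{proof}
{\bf Step 1. Model atoms.} The faces of the cuboctahedron span eight triangular and six square cones. The cubic group permutes the cones of each kind transitively, and it contains all symmetries of each cone. Hence $\phi^*$ has the same, fully symmetric, restriction to all cones of one kind. The function $\phi^{\rm h}$ consists of the same fourteen pieces. In both cases each direction $n$ lies on two cones of each kind.

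The operations \eqref{eq:stretch} and \eqref{eq:cap} commute with all rotations and reflections that fix $n$. So they can be applied to $\phi^{\rm h}$ as well. Cone by cone they have the same effect as for $\phi^*$, and Lemma~\ref{lem:bond} remains valid.

For $x\in G$ we start from $\phi^*$ or from $\phi^{\rm h}+\gamma\xi$, according to the type of $x$. The twelve directions correspond to the bonds at $x$, and the fourteen cones to the cells at $x$. We stretch by $s_b$ in the directions with $b\in\cB_G$, and we cap the others. These modifications take place in disjoint regions, which do not meet $\Sigma$. Call the result $\psi_x$. For small $\gamma$ we have $\psi_x\ge\frac12\phi_0$. At most $C|X\setminus G|$ directions are capped. Lemmas~\ref{lem:bond} and~\ref{lem:kink} give
\begin{align}
-\sum_{x\in G}J[\psi_x]\ge{}&e(a)|G|+\sum_{b\in\cB_G}(-\lambda s_b+2c_M\delta^6s_b^2)\nonumber\\
&+(\gamma-C_\delta\gamma^2)|G^{\rm h}|-C\delta^8|X\setminus G|.\label{eq:model}
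\end{align}
The model atoms have the correct bond lengths, but not the correct angles.

{\bf Step 2. Correcting the angles.} Let $T$ be a cell at $x$, and let $s_T$ be the vector of the strains of its edges. Let $Q'$ be the cone spanned by $T-x$, and let $Q$ be the corresponding model cone. Denote their edges by $n_i'$ and $n_i$, and their dihedral angles by $\alpha_i'$ and $\alpha$. Use cylindrical coordinates $(t,r,\varphi)$ about $n_i$ and about $n_i'$, with $\varphi$ measured from corresponding faces, and define
$$
A_i(t,r,\varphi)=(t,r,\varphi\,\alpha_i'/\alpha).
$$
Fix a smooth $\chi\ge0$ which equals $1$ on $[0,46^\circ]$ and vanishes beyond $49^\circ$. For $z\in Q$ put
$$
\tilde\Theta(z)=\sum_i\chi(\angle(z,n_i))A_i(z),\qquad\Theta(z)=|z|\,\tilde\Theta(z)/|\tilde\Theta(z)| .
$$
Every ray of $Q$ is within $45^\circ$ of an edge. The edges are at least $60^\circ$ apart, and each is more than $54^\circ$ away from the faces that do not contain it. Therefore $\Theta$ has the following properties.
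\begin{itemize}
\item $|\Theta(z)|=|z|$, and $\Theta=A_i$ within $10^\circ$ of $n_i$.
\item Up to an isometry, $D\Theta\in L^\infty(Q)$ is a smooth function of $s_T$, and $\Theta$ is the identity when $T$ is regular.
\item $\Theta$ maps each face of $Q$ onto the corresponding face of $Q'$, by a map that depends only on that face.
\end{itemize}
In particular, $\Theta$ is a bi-Lipschitz map of $Q$ onto $Q'$. The fourteen maps at $x$ fit together to a bi-Lipschitz map $\Theta_x$ of $\R^3$. By the first property, $x+\Theta_x$ maps the domain of $\psi_x$ onto
$$
\Omega_x=\{z\in\Ba(x,1.01):\ |z-x|\le|z-y|\text{ for all }y\in G\}.
$$
We define $\phi(x+\Theta_x(z))=\psi_x(z)$, and $\phi=0$ outside $\bigcup_x\Omega_x$.

Two domains $\Omega_x$ and $\Omega_y$ meet only if $b=\{x,y\}\in\cB_G$, and then they meet in a disc. On the sector of this disc inside a cell $T$, both traces of $\phi$ equal
$$
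\phi^*(a/2,r,\varphi\,\alpha/\alpha')-\kappa_M\delta^3s_b\,\zeta(r).
$$
Here $\alpha'$ is the dihedral angle of $T$ at $b$, and we have used the symmetry noted in Step 1. Hence $\phi$ is admissible for $G$. The bound on $\|\phi\|_*$ is clear. On $\Omega_x$ we have $\phi\ge\frac12\phi_x\ge\frac12\phi_y$ for all $y\in G$. By \eqref{eq:Sloc},
$$
S_G[\phi]=-\sum_{x\in G}J[\psi_x\circ\Theta_x^{-1}].
$$

{\bf Step 3. The cost of the correction in one cone.} We use \eqref{eq:Jw} and the identity $\phi_0\circ\Theta=\phi_0$. Let $w=\psi_x-\phi_0$, and let $P$ be the part of the domain of $\psi_x$ in $Q$. After the correction, this cone contributes
\begin{equation}\label{eq:cone}
\int_P\Big(\frac1{8\pi}\big|(D\Theta)^{-T}\nabla w\big|^2+q(w)\Big)|\det D\Theta|+\sum_i\frac{\alpha_i'}\alpha\,j_i
\end{equation}
to the right side of \eqref{eq:Jw}. Here $j_i$ is the sum of the last two terms of \eqref{eq:Jw}, taken over the parts in $Q$ of the $i$-th face and of the cap behind it. It is zero if the direction $n_i$ is capped. The expression \eqref{eq:cone} is linear in the data
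$$
\sd=\big(1_P\nabla w\otimes\nabla w,\ 1_Pq(w),\ (j_i)_i\big),
$$
which we measure in the $L^1$ norm. Let $\Xi_x(s_T,\sd)$ be \eqref{eq:cone} minus its value for $\Theta={\rm id}$ and $\alpha_i'=\alpha$. For fixed $\sd$ this is a smooth function of $s_T$ which vanishes at $0$. Its first and second derivatives are bounded by $C\|\sd\|$.

Let $\sd_0$ be the data of the unmodified function $\phi^*$. By Lemma~\ref{lem:per}, $\|\sd_0\|\le C\delta^8$. We claim that
\begin{equation}\label{eq:data}
\|\sd-\sd_0\|\le C_M\delta^7|s_T|+C_\delta\gamma\,1_{\{x\in G^{\rm h}\}}+C\delta^8\,1_{\{\text{an edge of $Q$ is capped}\}}.
\end{equation}
The last two terms account for $\gamma\xi$ and for capping. Stretching by $s$ adds or removes a part of the support of volume at most $C_M\delta|s|$, on which $|\nabla w|^2+q(w)\le C_M\delta^6$. The term with $\omega$ changes the two densities by at most $C_M\delta^5|s|$, on a set of volume $C_M\delta^2$. Finally $|dj_i/ds|\le C_M\delta^7$ by \eqref{eq:edge} and Lemma~\ref{lem:per}(ii). This proves \eqref{eq:data}.

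{\bf Step 4. Cancellation of the linear terms.} Suppose that all vertices of $T$ belong to $G$. The function
$$
s_T\mapsto\sum_{x\text{ vertex of }T}\Xi_x(s_T,\sd_0)
$$
is invariant under the symmetry group of the regular cell, which is transitive on the edges. Its differential at $0$ is therefore a multiple of $\sum_{b\subset T}s_b$. The function vanishes when all strains are equal, because $T$ is then regular. Hence the differential is zero, and the function is $O(\delta^8|s_T|^2)$.

We combine this with \eqref{eq:data} and with $C_\delta\gamma|s_T|\le\delta^7|s_T|^2+C_\delta'\gamma^2$, and get
$$
\sum_{x\text{ vertex of }T}\Xi_x(s_T,\sd)\le C_M\delta^7|s_T|^2+C_\delta\gamma^2|T\cap G^{\rm h}| .
$$
There are at most $C|X\setminus G|$ other cells with a vertex in $G$. For these we only use $|s_T|\le CM\delta$. Each contributes at most $C_M\delta^9+C_\delta\gamma^2|T\cap G^{\rm h}|$.

We subtract these errors from \eqref{eq:model}. Taking first $\delta$ small depending on $M$, and then $\gamma$ small depending on $\delta$, we obtain \eqref{eq:trial}.
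\end{proof}

\section{Proof of Theorem~\ref{thm:MTF}}\label{sec:MTF}

The upper bound is Lemma~\ref{lem:up}. The lower bound follows from \eqref{eq:dual} and the next proposition.

\begin{prop}\label{prop:all}~\\
Let $a=2-\delta$ with $\delta>0$ small, and put $p=\lambda/\nu$. For every finite $X\subset\Lambda_L$ there is an admissible $\phi$ with $\|\phi\|_*\le C|X|$ such that $S_X[\phi]$ is bounded below by the right side of \eqref{eq:MTF}.
\end{prop}

\begin{proof}
Let $X_1$ be a maximal subset of $X$ with mutual distances at least $2-\epsilon$. We apply Propositions~\ref{prop:pack} and~\ref{prop:trial} to $X_1$. This gives sets $G\subset Y\subset X_1$ and a potential for $G$. Using Lemma~\ref{lem:teller}, we add the points of $X_1\setminus G$ one at a time, and then those of $X\setminus X_1$. The hypothesis of \eqref{eq:teller} is preserved at each step. Let $\phi$ be the final potential.

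Put $\cB'=\cB\setminus\cB_G$. Each bond $b\in\cB'$ has an end in $X_1\setminus G$, and $2-|b|=\delta-s_b$. We count $b$ when its later end is added. Each point has at most twelve bonds. Each point of $X\setminus X_1$ is within $2-\epsilon$ of $X_1$. The last terms of \eqref{eq:teller} therefore add up to at least
$$
c\sum_{b\in\cB'}(\delta-s_b)_+^8+c\,\epsilon^8|X\setminus X_1| .
$$

We now add \eqref{eq:trial} and $p$ times \eqref{eq:pack}. The linear terms of the bonds in $\cB_G$ cancel. Recall that $p\asymp\lambda\asymp\delta^7$ and $e(a)-E_{\rm at}\le C\delta^8$. For small $\delta$ we obtain
\begin{align}
S_X[\phi]&-e(a)|X|+p\big(L^3-v(a)|X|\big)+CL^2\nonumber\\
&\ge c_M\delta^6\sum_{b\in\cB_G}s_b^2+\frac\gamma2|G^{\rm h}|+c\delta^7|X\setminus Y|+\sum_{b\in\cB'}\Psi(s_b)-C\delta^8|X\setminus G|,\label{eq:sum}
\end{align}
where $\Psi(s)=c(\delta-s)_+^8+\lambda(s-C_0s^2)$. Since $C_0|s_b|\le\frac12$, Young's inequality gives
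$$
\Psi(s_b)\ge\tfrac12\lambda|s_b|-C\lambda^{8/7}\ge c\delta^7|s_b|-C\delta^8 .
$$
We have $|\cB'|\le12|X\setminus G|$. Every point of $Y\setminus G$ lies in a cell with an edge such that $|s_b|>M\delta$. This edge belongs to $\cB'$, and it serves a bounded number of points. The last three terms of \eqref{eq:sum} are therefore at least
$$
c\delta^7|X\setminus Y|+cM\delta^8|Y\setminus G|-C\delta^8|X\setminus G| .
$$
Here $c$ and $C$ do not depend on $M$. We fix $M$ large, and then take $\delta$ small, so that this is at least $\delta^8|X\setminus G|$. The left side of \eqref{eq:sum} is then at least $c_\delta\mathcal D$, where
$$
\mathcal D=|X\setminus G|+|G^{\rm h}|+\sum_{b\in\cB_G}s_b^2 .
$$

It remains to bound $\cN_{R,\eta}(X)$ by a multiple of $\mathcal D$. Call a point of $X$ \emph{flawed} if it lies outside $G$, or in $G^{\rm h}$, or on a bond of $\cB_G$ with $|s_b|>\eta'$. There are at most $2\eta'^{-2}\mathcal D$ flawed points if $\eta'\le1$. We can choose $R'$ and $\eta'$ such that $X$ is $(R,\eta)$-close to $\cL_a$ at every $x$ with no flawed point in $\Ba(x,R')$. Indeed, a local limit of counterexamples with $R'\to\infty$ and $\eta'\to0$ would have regular cells of edge $a$ and only points of type c, and so would be congruent to $\cL_a$. Since the points of $G$ are separated, $\cN_{R,\eta}(X)\le CR'^3\eta'^{-2}\mathcal D$.
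\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:energy}}\label{sec:Q}

We return to the units of the introduction. All limits are taken along \eqref{eq:seq}, and constants may now depend on $a$.

\subsection{Lower bound}~\\
Let $H(X)$ be the operator \eqref{eq:H} with the nuclei fixed at $\ell X$ and without their kinetic energy.

\begin{prop}\label{prop:Qlow}~\\
Fix $A>0$. Uniformly in all $X$ with $|X|=K$ and all admissible $\phi$ with $\|\phi\|_*\le AK$,
\begin{align}
H(X)&\ge\cE\,\big(S_X[\phi]-o(K)\big),\label{eq:Qlow}\\
H(X)&\ge\tfrac12\sum\nolimits_jH_{\bf A}^{(j)}+\cE\,\big(S_X[\phi]-CK\big).\label{eq:stab}
\end{align}
\end{prop}

\begin{proof}
By \eqref{eq:LO} and \eqref{eq:dual}, every electronic state satisfies
\begin{equation}\label{eq:Q1}
\cE^{-1}\langle H(X)\rangle\ge S_X[\phi]+\int F(\phi)+{\mathsf t}-\int\rho\,\phi-CZ^{-2/3}({\mathsf t}+K).
\end{equation}
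The choice $U=4\phi$ in \eqref{eq:LT} gives $\frac14{\mathsf t}-\int\rho\,\phi\ge-CK$, and hence \eqref{eq:stab}.

Let $0<\varepsilon<\frac14$ and $0<r<1$, and put $u=|\phi-\phi*g_r|$. Then $\int u\le rAK$ and $\int u^{11/4}\le CK$. By H\"older's inequality, $\int(u^{3/2}+u^{5/2})\le Cr^{1/7}K$. We apply \eqref{eq:coh} with $U=\phi/(1-2\varepsilon)$ and \eqref{eq:LT} with $U=u/\varepsilon$. This gives
$$
(1-\varepsilon){\mathsf t}-\int\rho\,\phi\ge-\int F_\beta\Big(\frac\phi{1-2\varepsilon}\Big)-Ch^2r^{-2}K-C_\varepsilon r^{1/7}K .
$$
The remaining term $\varepsilon{\mathsf t}$ in \eqref{eq:Q1} absorbs $CZ^{-2/3}{\mathsf t}$. By \eqref{eq:F},
$$
\sup_{t>0}\frac{|F_\beta(t/(1-2\varepsilon))-F(t)|}{t+t^{11/4}}\to0\qquad\text{as }\beta\to\beta_\infty\text{ and }\varepsilon\to0 .
$$
We take the limit \eqref{eq:seq}, in which $h\to0$. Then we let $r\to0$, and finally $\varepsilon\to0$. This proves \eqref{eq:Qlow}.
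\end{proof}

\subsection{Upper bound}~\\
Let $\cL$ be a lattice with Voronoi cell $W$ of volume $v(a)$. Let $\rho^*\ge0$ be periodic with $\int_W\rho^*=1$. Assume that in $W$ we have $\rho^*\le C|z|^{-3/2}$, and $\rho^*\le C|z|^{-1/2}$ if $\beta_\infty=\infty$. The density in \eqref{eq:ea} has these properties. Choose $Y\subset\cL$ with $|Y|=K$ such that $Y+W+\Ba(0,1)$ lies in a cube of side $L+C$. Put $\rho_Y=\rho^*1_{Y+W}$.

\begin{prop}\label{prop:Qup}~\\
We have $E^{\rm Q}\le\cE\,\big(\cE_Y^{\rm MTF}[\rho_Y]+o(K)\big)$.
\end{prop}

\begin{proof}
We first work in the larger cube. Let $r$ be small. We put the electrons in the state \eqref{eq:cohup} with $\rho=\rho_Y$. For each $y\in Y$, take the Gaussian of the lowest Landau level centred on the field line through $\ell y$. Multiply it by a cut-off which is supported in $\Ba(\ell y,\ell r)$ and equals $1$ on $\Ba(\ell y,\ell r/2)$. We put one nucleus in each of these orbitals.

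The kinetic energy of such a nucleus comes only from the gradient of the cut-off. Since the Gaussian decreases away from the field line, this energy is at most $C(\ell r)^{-2}\le Ch^2r^{-2}\cE$. The supports are disjoint, so symmetrisation or antisymmetrisation does not change the energy. The total energy, divided by $\cE$, is at most
$$
\int\tau_\beta(\rho_Y)+\sup_X\cC_X[\rho_Y*g_r]+Ch^2r^{-2}K,
$$
where $X$ arises from $Y$ by moving each point by at most $r$.

We have $D(\rho_Y*g_r)\le D(\rho_Y)$. Newton's theorem and the bound on $\rho^*$ then give
$$
\cC_X[\rho_Y*g_r]\le\cC_X[\rho_Y]+Cr^{1/2}K .
$$
Next use \eqref{eq:Cloc} with a small fixed $r_0$. By \eqref{eq:neu}, $D(\rho_Y-\fm_Y)\le CK$ and $D(\fm_X-\fm_Y)\le\varepsilon(r)K$. Here and below $\varepsilon(r)\to0$ as $r\to0$; we use that $x\mapsto\fm_x$ is continuous with values in the dual of $H^1(W)$. The function $x\mapsto\int\rho^*k_x$ is continuous as well. Hence $\cC_X[\rho_Y]\le\cC_Y[\rho_Y]+\varepsilon(r)K$, and $|\cC_Y[\rho_Y]|\le CK$.

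To fit the state into the actual cube, we contract $Y$, $\rho_Y$ and $r$ by the factor $\mu=L/(L+C)\to1$. This multiplies the Coulomb energy by $\mu^{-1}$. It replaces the kinetic term by $K\mu^3\int_W\tau_\beta(\mu^{-3}\rho^*)$. This integral tends to $\int_W\tau(\rho^*)$ by dominated convergence, since $\tau_\beta(s)\le Cs^3$ in all cases, and $\tau_\beta(s)\le Cs^{5/3}$ if $\beta_\infty<\infty$. We take the limit \eqref{eq:seq} and then let $r\to0$.
\end{proof}

\subsection{States of low energy}~\\
Lemma~\ref{lem:up} and Proposition~\ref{prop:Qup} give $E^{\rm Q}\le K\cE(e(a)+o(1))$. Let $2R_0-\delta_0<a<2R_0$. The kinetic energy of the nuclei in \eqref{eq:H} is non-negative. For each position of the nuclei we apply \eqref{eq:Qlow} with the potential from Proposition~\ref{prop:all}. Since $L^3=v(a)K$ and $L^2=o(K)$, we obtain the operator inequality
\begin{equation}\label{eq:op}
H\ge\cE\,\big(e(a)K+c\,\cN_{R,\eta}-o(K)\big).
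\end{equation}
This proves \eqref{eq:main} and the convergence of the energy. If $a\ge2R_0$, then $e(a)=E_{\rm at}$, and we use instead $\phi=\max_{x\in X}\phi_x$. It satisfies $S_X[\phi]\ge KE_{\rm at}$ by Lemma~\ref{lem:teller}. Together with Lemma~\ref{lem:per}(iii), this proves Theorem~\ref{thm:energy}.

\subsection{Gibbs states}~\\
It remains to show that the Gibbs state $\Gamma$ has low energy if $\vartheta=o(\vartheta_1)$, where $\vartheta_1=\cE/Z=Z^{4/5}B^{2/5}$. Let $\mathsf s$ be its entropy. The Gibbs variational principle, for $H$ and for $H_{\rm kin}$, gives
$$
\tr[H\Gamma]\le E^{\rm Q}+\vartheta\,\mathsf s,\qquad
\mathsf s\le\vartheta_1^{-1}\tr[H_{\rm kin}\Gamma]+\log\tr e^{-H_{\rm kin}/\vartheta_1}.
$$
By Jensen's inequality, a one-particle partition function is at most the volume of the cube times the diagonal of the heat kernel on $\R^3$. We have $B\ell^3\vartheta_1^{1/2}=Z$ and $\vartheta_1\le CB$. Summing over the Landau levels, we get the bound $CKZ$ for an electron and $CKZ^2m^{3/2}$ for a nucleus.

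For $n$ bosons or fermions with non-negative energies and one-particle partition function $z_1$, the partition function is at most $u^{-n}e^{2uz_1}$ for every $0<u\le\frac12$. We take $u=\frac12$ for the electrons and $u=\frac12Z^{-2}m^{-3/2}$ for the nuclei. As $m\le e^Z$, this gives $\log\tr e^{-H_{\rm kin}/\vartheta_1}\le CKZ$. By \eqref{eq:stab} we also have $H_{\rm kin}\le2H+CK\cE$. Hence
$$
\tr[H\Gamma]\le E^{\rm Q}+\frac\vartheta{\vartheta_1}\big(2\tr[H\Gamma]+CK\cE\big).
$$
Since $E^{\rm Q}=O(K\cE)$, the state has low energy. This finishes the proof of Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem~\ref{thm:high}}\label{sec:high}

Let $\bar\rho=1/v(a)$. For a lattice $\cL$ of density $\bar\rho$, let $\mathcal G$ be the periodic potential, with mean zero, of unit charges on $\cL$ in the uniform background $-\bar\rho$. The Madelung energy is
$$
\tfrac12\lim_{z\to0}\big(\mathcal G(z)-|z|^{-1}\big)=:-\mathsf m_\cL/a .
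$$
We use the fact that $\mathsf m_{\rm bcc}>\mathsf m_{\rm fcc}$. This was found numerically by Fuchs \cite{Fu}. It is a special case of the theorem of Muratov and Novaga \cite{MN} that the bcc lattice is the unique minimiser of the Madelung energy among lattices of given density.

{\bf Upper bound.} Apply Proposition~\ref{prop:Qup} to the bcc lattice with $\rho^*=\bar\rho$. Each cell is neutral and has cubic symmetry, so its potential is $O(|z|^{-5})$. The sum of these potentials over the lattice is $\mathcal G$ plus a constant, and the constant does not contribute to the energy of a neutral cell. Hence $\cC_Y[\rho_Y]/K\to-\mathsf m_{\rm bcc}/a$, and
\begin{equation}\label{eq:bcc}
\limsup\frac{E^{\rm Q}}{K\cE}\le e_1:=v(a)\tau(\bar\rho)-\frac{\mathsf m_{\rm bcc}}a .
\end{equation}

{\bf The perfect fcc lattice.} Now let $\mathcal G$ and $W$ belong to $\cL_a$. Define $\mu$ by $f(\mu)=\bar\rho$. For small $a$ we have $\mu\ge ca^{-2}$, so $\psi=\mu+\mathcal G$ is positive. The functional \eqref{eq:J} does not depend on the small radius $r_0$. Integrating by parts and letting $r_0\to0$, we find
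$$
e_2:=-J_W[\psi]=v(a)\tau(\bar\rho)-\frac{\mathsf m_{\rm fcc}}a-\int_W\big(F(\mu+\mathcal G)-F(\mu)-f(\mu)\mathcal G\big).
$$
Write $\mathcal G=a^{-1}\mathcal G_1(\cdot/a)$. The last integral is at most
$$
\frac Ca\int_{W/a}|\mathcal G_1|\,\Big|\frac{f(\mu+\mathcal G_1/a)}{f(\mu)}-1\Big| .
$$
This is $o(1/a)$ as $a\to0$, by dominated convergence. Indeed $a\mu\to\infty$, the function $f(t)$ is asymptotic to a multiple of $t^{3/2}$ or of $t^{1/2}$, and $\mathcal G_1\in L^{5/2}$. We fix $a$ so small that $e_2>e_1$.

{\bf Nearly perfect configurations.} Choose $0\le\chi\in C_0^\infty(\Ba(0,0.73a))$ with cubic symmetry and $\sum_{y\in\cL_a}\chi(\cdot-y)=1$. Let $R=10a$. Given $X$, let $G$ be the set of points at which $X$ is $(R,\eta)$-close to $\cL_a$. The points of $G$ are at least $a-\eta$ apart. For $x\in G$, let $\iota_x$ be an isometry with $\iota_x(0)=x$ that maps $\cL_a$ onto the approximating copy. Then
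$$
\phi=\sum_{x\in G}(\chi\psi)\circ\iota_x^{-1}
$$
is admissible for $G$ if $\eta$ is small.

We split \eqref{eq:Sloc}, with $r_0=a/4$, over the Voronoi cells of $G$. Each point contributes at least $-C$. Suppose that all points $y\in X$ within $3a$ of $x$ belong to $G$. Then each $\iota_x^{-1}\iota_y$ is within $O(\eta)$ of a symmetry of $\cL_a$. Since isometries act continuously on $H^1$, the contribution of $x$ tends to $e_2$ as $\eta\to0$, uniformly in $X$. There are at most $C\cN_{R,\eta}(X)$ other points in $G$. We add the points of $X\setminus G$ by Lemma~\ref{lem:teller}. For a small fixed $\eta$ we obtain an admissible potential for $X$ with $\|\phi\|_*\le CK$ and
$$
S_X[\phi]\ge\tfrac12(e_1+e_2)K-C\cN_{R,\eta}(X).
$$
By \eqref{eq:Qlow} and \eqref{eq:bcc}, states of low energy satisfy
$$
\liminf K^{-1}\tr[\cN_{R,\eta}\Gamma]\ge\frac{e_2-e_1}{2C}>0 .
$$
This finishes the proof of Theorem~\ref{thm:high}.\qed

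\begin{thebibliography}{LSY2}

\bibitem[BLB]{BLB} X.~Blanc and C.~Le Bris, \emph{Periodicity of the infinite-volume ground state of a one-dimensional quantum model}, Nonlinear Anal. \textbf{48} (2002), 791--803.

\bibitem[BL]{BL} X.~Blanc and M.~Lewin, \emph{The crystallization conjecture: a review}, EMS Surv. Math. Sci. \textbf{2} (2015), 255--306.

\bibitem[Fi]{Fi} O.~B.~Firsov, \emph{Interaction energy of atoms for small nuclear separations}, Soviet Phys. JETP \textbf{5} (1957), 1192--1196.

\bibitem[FT]{FT} L.~Flatley and F.~Theil, \emph{Face-centered cubic crystallization of atomistic configurations}, Arch. Ration. Mech. Anal. \textbf{218} (2015), 363--416.

\bibitem[Fo]{Fo} S.~Fournais, \emph{Spectral confinement and current for atoms in strong magnetic fields}, arXiv:math-ph/0608058.

\bibitem[Fu]{Fu} K.~Fuchs, \emph{A quantum mechanical investigation of the cohesive forces of metallic copper}, Proc. Roy. Soc. London A \textbf{151} (1935), 585--602.

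\bibitem[FGP]{FGP} I.~Fushiki, E.~H.~Gudmundsson and C.~J.~Pethick, \emph{Surface structure of neutron stars with high magnetic fields}, Astrophys. J. \textbf{342} (1989), 958--975.

\bibitem[Ha1]{Ha1} T.~C.~Hales, \emph{A proof of the Kepler conjecture}, Ann. of Math. \textbf{162} (2005), 1065--1185.

\bibitem[Ha2]{Ha2} T.~C.~Hales, \emph{Dense sphere packings: a blueprint for formal proofs}, Cambridge University Press, 2012.

\bibitem[HF]{HF} T.~C.~Hales and S.~P.~Ferguson, \emph{A formulation of the Kepler conjecture}, Discrete Comput. Geom. \textbf{36} (2006), 21--69; arXiv:math/9811072.

\bibitem[H+]{Rev} T.~C.~Hales, J.~Harrison, S.~McLaughlin, T.~Nipkow, S.~Obua and R.~Zumkeller, \emph{A revision of the proof of the Kepler conjecture}, Discrete Comput. Geom. \textbf{44} (2010), 1--34.

\bibitem[La]{La} D.~Lai, \emph{Matter in strong magnetic fields}, Rev. Mod. Phys. \textbf{73} (2001), 629--661.

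\bibitem[Li]{Li} E.~H.~Lieb, \emph{Variational principle for many-fermion systems}, Phys. Rev. Lett. \textbf{46} (1981), 457--459.

\bibitem[LO]{LO} E.~H.~Lieb and S.~Oxford, \emph{Improved lower bound on the indirect Coulomb energy}, Int. J. Quantum Chem. \textbf{19} (1981), 427--439.

\bibitem[LS]{LS} E.~H.~Lieb and B.~Simon, \emph{The Thomas-Fermi theory of atoms, molecules and solids}, Adv. Math. \textbf{23} (1977), 22--116.

\bibitem[LSY1]{LSY1} E.~H.~Lieb, J.~P.~Solovej and J.~Yngvason, \emph{Asymptotics of heavy atoms in high magnetic fields: I. Lowest Landau band regions}, Comm. Pure Appl. Math. \textbf{47} (1994), 513--591.

\bibitem[LSY2]{LSY2} E.~H.~Lieb, J.~P.~Solovej and J.~Yngvason, \emph{Asymptotics of heavy atoms in high magnetic fields: II. Semiclassical regions}, Comm. Math. Phys. \textbf{161} (1994), 77--124.

\bibitem[MN]{MN} C.~B.~Muratov and M.~Novaga, \emph{BCC optimality for the three-dimensional Coulomb lattice energy}, arXiv:2610.29732.

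\bibitem[MS]{MS} C.~B.~Muratov and T.~M.~Simon, \emph{Wigner crystallization in the plane}, arXiv:2612.00414.

\bibitem[PS]{PS} M.~Petrache and S.~Serfaty, \emph{Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn-Kumar conjecture}, Proc. Amer. Math. Soc. \textbf{148} (2020), 3047--3057.

\bibitem[Ru]{Ru} M.~Ruderman, \emph{Matter in superstrong magnetic fields: the surface of a neutron star}, Phys. Rev. Lett. \textbf{27} (1971), 1306--1308.

\bibitem[Si]{Si} B.~Simon, \emph{Schr\"odinger operators in the twenty-first century}, in: Mathematical Physics 2000, Imperial College Press, 2000, 283--288.

\bibitem[Th]{Th} F.~Theil, \emph{A proof of crystallization in two dimensions}, Comm. Math. Phys. \textbf{262} (2006), 209--236.

\bibitem[Y]{Y} J.~Yngvason, \emph{Thomas-Fermi theory for matter in a magnetic field as a limit of quantum mechanics}, Lett. Math. Phys. \textbf{22} (1991), 107--117.

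\end{thebibliography}

\end{document}
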